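\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem*{theocite}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\HH}{{\rm H}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Bs}{{\rm Bs}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}
\title{Sharp bounds for Nori's connectivity theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth complex projective variety of dimension $N+1$, and let
$\X_T\to T$ be a family of degree $d$ hypersurfaces of $Y$, of codimension
$c$ in the linear system. Otwinowska proved that
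$\HH^{q+1}(\Omega^p_{Y\times T,\X_T})$ vanishes for large $d$ if
$c\le(1-\varepsilon)d^r/r!$, where $r=N-q$. We replace this bound by the
least value at $d$ of the Hilbert function of an $r$-dimensional
subvariety of $Y$, minus a constant. For $c\le\varepsilon d^{r+1}$ we show
that Nori's theorem holds, in its whole range, on the complement of a
subvariety of relative dimension at most $r$. For every $Y$ and large $d$,
this gives the exact bound on $c$ for the vanishing of
$\HH^{k+1}(Y\times T,\X_T)$, $N<k<2N$. It also shows that Otwinowska's
algebraicity conjecture is true in even degree, in a much larger range
than predicted. In odd degree the conjecture is false.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Nori's connectivity theorem}
Let $Y$ be a smooth connected complex projective variety of dimension
$N+1\ge2$, with a very ample sheaf $\OO(1)$. A \emph{family of corank at
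most $c$} is a smooth connected algebraic variety $T$ with a morphism
$\phi\colon T\to\PP\HH^0(Y,\OO(d))$ such that
\begin{itemize}
\item the total space $\X_T\subset\Y_T=Y\times T$ of the hypersurfaces
$X_t$ is smooth, and
\item $\dim\coker d\phi(t)\le c$ for all $t\in T$.
\end{itemize}
Some of the $X_t$ may be singular. We write $\Omega^p_{\Y_T,\X_T}$ for the
kernel of $\Omega^p_{\Y_T}\to\Omega^p_{\X_T}$. Singular cohomology has
rational coefficients unless otherwise stated. Throughout the paper, the
integers $q$ and $r$ are related by
$$q+r=N.$$
The notation $d\gg0$ means that $d$ exceeds a bound which depends on
$(Y,\OO(1))$ and on the data fixed in the statement, but not on the family.

\begin{theocite}[Nori \cite{nori}]
If $d\gg0$ and $c=0$, then $\HH^k(\Y_T,\X_T)=0$ for $k\le 2N$.
\end{theocite}

Effective versions are due to Paranjape \cite{par} and Nagel \cite{nagel}.
In projective space, Asakura and Saito \cite{AS} and Voisin \cite{Vgeo}
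allow $c$ to grow linearly with $d$. The strongest result we know of for
positive corank is the following.

\begin{theocite}[Otwinowska {\cite[Theorem 1]{O}}]
Fix $0<\varepsilon<1$, $p\ge0$ and $1\le r\le N+1$. If $d\gg0$ and
$c\le(1-\varepsilon)d^r/r!$, then
$\HH^{q+1}(\Y_T,\Omega^p_{\Y_T,\X_T})=0$.
\end{theocite}

She deduces that $\HH^k(\Y_T,\X_T)=0$ for $k\le2q+2$ in the same range.
She also shows that the leading term of the bound is optimal when $Y$
contains a linear space of dimension $r\le N/2$ and $p\ge q$.

\subsection{Vanishing theorems}
Two questions remain. What is the right bound for a given $Y$? And what
survives of Nori's theorem beyond that bound?

Let $h_\Gamma$ denote the Hilbert function of a subvariety
$\Gamma\subset Y$, and set
$$h_r(d)=\min\{h_\Gamma(d)\ :\ \Gamma\subset Y\text{ irreducible of
dimension }r\}.$$
One has $h_r(d)\ge\binom{d+r}{r}$. For $d\gg0$, $h_r$ is a polynomial with
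leading term $\delta_rd^r/r!$, where $\delta_r$ is the least degree of an
$r$-dimensional subvariety of $Y$ (see Section \ref{notation}).

\begin{theo}\label{vanishing}
Fix $p\ge0$ and $1\le r\le N+1$. There is a constant $C$, depending only
on $Y$, $\OO(1)$ and $p$, such that every family of corank at most
$$c\le h_r(d)-C$$
satisfies, for all $j\le q+1$ and all $t\in T$,
$$\HH^j(Y_t,\Omega^p_{\Y_T,\X_T}|_{Y_t})=0\qquad\text{and}\qquad
\HH^j(\Y_T,\Omega^p_{\Y_T,\X_T})=0 .$$
\end{theo}

Thus the factor $1-\varepsilon$ becomes $\delta_r$, and the only loss is
an additive constant. Beyond this bound, the failure of connectivity is
concentrated on a small subvariety.

\begin{theo}\label{support}
There is $\varepsilon>0$, depending only on $Y$ and $\OO(1)$, with the
following property. Let $0\le s\le N$ and $d\gg0$. For every family of
corank at most $c\le\varepsilon d^{s+1}$ there is a Zariski closed subset
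$Z\subset\Y_T$ such that
$$\HH^k(\Y_T\setminus Z,\ \X_T\setminus Z)=0\qquad\text{for all }k\le2N,$$
and $\dim Z_t\le s$ for all $t$ outside a closed subset of codimension at
least two in $T$.
\end{theo}

For $c=0$ the set $Z$ we construct is empty, and this is Nori's theorem.

\subsection{Algebraicity conjecture}
Let $\HH^k(\X_T)_v\subset\HH^{k+1}(\Y_T,\X_T)$ be the cokernel of
$\HH^k(\Y_T)\to\HH^k(\X_T)$. Conjecture 1 of \cite{O} predicts that, for
fixed $b$, $d\gg0$ and $c\le b\,d^r/r!$, the regulator
$$\CH^p(\X_T,p-q)\otimes\C\to F^p\HH^{p+q}(\X_T,\C)_v$$
is surjective. Conjecture 2 is its topological form. It predicts that
$\HH^{2q}(\X_T)_v$ is spanned by cycle classes, and that
$\HH^{2q+1}(\X_T,\C)_v$ is spanned by the regulators of
$\CH^{q+1}(\X_T,1)$ and their conjugates. The case $p+q=N$, $q\ge N/2$,
with smooth fibres, is proved in \cite{Ohodge,O}.

We call a class in $\HH^{2q+1}(\Y_T,\X_T)$ \emph{algebraic} if it is the
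image of the class of a rational cycle of codimension $q$ on $\X_T$.

\begin{theo}\label{algebraic}
Let $1\le r\le N$. There are constants $\varepsilon>0$ and $C$, depending
only on $Y$ and $\OO(1)$, such that the following holds for $d\gg0$ and
every family of corank at most $c$.
\begin{enumerate}
\item If $c\le\varepsilon d^{r+2}$, every Hodge class of type $(q,q)$ in
$\HH^{2q+1}(\Y_T,\X_T)$ is algebraic.
\item If $c\le h_{r+1}(d)-C$, every class in $\HH^{2q+1}(\Y_T,\X_T)$ is
algebraic.
\item Fix a real number $b>0$. If $c\le b\,d^r/r!$, a basis of
$\HH^{2q+1}(\Y_T,\X_T)$ is given by the irreducible subvarieties of
codimension $q$ in $\X_T$ which dominate $T$ and whose general fibre has
degree at most $b$.
\end{enumerate}
\end{theo}

Part (2) proves Conjecture 1 for $p=q$, and Conjecture 2 in every even
degree, for $c$ of order $d^{r+1}$ instead of $d^r$. For $p<q$ the target
of the regulator vanishes. For $p>q$ we shall see that the conjecture
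fails.

\subsection{The exact bound}
Let $1\le r\le N/2$. Define $\Lambda_{2q}\subset\PP\HH^0(Y,\OO(d))$ to be
the set of smooth hypersurfaces containing an $r$-dimensional subvariety
of degree at most $\deg Y$. Let $\Lambda_{2q+1}$ be the union of
$\Lambda_{2q}$ and of the set of smooth $X$ with the following property:
some nonzero $r$-cycle $z$, whose support has degree at most $\deg Y$ and
meets $X$ properly, satisfies $z\cdot X=0$ as a cycle. These sets are
constructible, since for fixed $d$ the intersection multiplicities are
bounded and the coefficients of $z$ can then be taken bounded.

\begin{theo}\label{exact}
Let $1\le r\le N/2$, $k\in\{2q,2q+1\}$ and $d\gg0$. Then
$\HH^{k+1}(\Y_T,\X_T)$ vanishes for every family of corank at most $c$ if
and only if $c<\codim\Lambda_k$.
\end{theo}

For $Y=\PP^{N+1}$ the condition reads $c<\binom{d+r}{r}-(r+1)(q+1)$. For
surfaces in $\PP^3$ this is the bound $d-3$ of the explicit
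Noether--Lefschetz theorem of Green and Voisin \cite{GNL,VNL}.

\subsection{Some examples}

\begin{theo}\label{examples}
Fix $p$ and $1\le r\le N$.
\begin{enumerate}
\item Assume $p>N$. For $d\gg0$ there are a family of corank at most
$h_r(d)$ and a point $t$ such that
$\HH^{q+1}(Y_t,\Omega^p_{\Y_T,\X_T}|_{Y_t})\ne0$.
\item Assume $r\le N/2$ and $p\ge q$, and fix a smooth connected
subvariety $\Gamma\subset Y$ of dimension $r$. For $d\gg0$ there is a
family of smooth hypersurfaces, of corank at most $h_\Gamma(d)$, such that
$$\HH^{q+1}(\Y_T,\Omega^p_{\Y_T,\X_T})\neq0\quad\text{and}\quad
F^pW_{p+q}\HH^{p+q}(\X_T,\C)_v\ne0 .$$
This remains true over every dense open subset of $T$. If corank
$h_\Gamma(d)+1$ is allowed, one can take $\phi$ to be a locally closed
embedding.
\end{enumerate}
\end{theo}

\subsubsection{Optimality}
By (1), the fibrewise statement of Theorem \ref{vanishing} is optimal up
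to the constant $C$, for every $Y$, every $r\le N$ and every $p>N$. By
(2), so is the global statement when $r\le N/2$, $p\ge q$ and $h_r$ is
attained by a smooth subvariety.

Now take $\Gamma$ of dimension $r+1\le N/2$. Then (2) gives a class of
type $(q+1,q-1)$ in $\HH^{2q}(\X_T)_v$, so Theorem \ref{algebraic}(2) is
optimal in the same sense. Taking $\dim\Gamma=s+1\le N/2$ shows that the
exponent in Theorem \ref{support} cannot be raised.

\subsubsection{Higher Chow groups}
The regulators of $\CH^p(\X_T,p-q)$ and their conjugates span a Hodge
substructure of pure type $(p,p)$. For $p>q$ it meets $W_{p+q}$ trivially.
Hence, for every $Y$ and $b=\deg Y+1$, part (2) disproves Conjecture 1 of
\cite{O} whenever $p>q$ and $N/2\le q<N$. It also disproves Conjecture 2
in every odd degree $k$ with $N<k<2N$. Theorem \ref{support} provides a
substitute: for $k\le2N$, the group $\HH^k(\Y_T,\X_T)$ equals the relative
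cohomology with supports in $Z$.

\subsection{Summary}
All the positive results come from one construction. We find many forms
$g$, of degree small compared with $d$, which multiply every form of
degree $d$ into the ideal generated by the tangent space of the family.
Multiplication by a power of $g$ then factors through the cohomology
attached to the complete linear system, which vanishes. Therefore Nori's
theorem holds on the open set $g\neq0$.

Several ingredients are due to others. The passage from coherent to
singular cohomology by means of weights is Nori's. Extracting a subvariety
of small degree from an ideal with small Hilbert function is the method of
\cite{Ohodge}. In Lemma \ref{squares} we obtain the square of an ideal by
differentiating a relation. This device appears in \cite{Vcomp,Ohodge},
where one differentiates along a Hodge locus. Lemma \ref{green} is a weak
form of Green's vanishing theorem \cite[3.a.1]{green}. The control of pole
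orders in Section \ref{secsupport} is in the spirit of \cite{DD}. Versions
of Nori's theorem for complements of normal crossing divisors are in
\cite{AS,bouali,aguilar}, whereas the divisor removed here may have
arbitrary singularities.

We do not determine the best values of $C$ and $\varepsilon$. For $r>N/2$
we prove optimality only for the fibrewise statement. Among the degrees
$N\le k<2N$, Theorem \ref{exact} leaves out $k=N$ when $N$ is odd.

\section{Proof of Theorem \ref{vanishing}}

\subsection{Notation}\label{notation}
Put $n=N+1$ and $L=\OO_Y(d)$. Embed $Y$ in $\PP^\nu$ by $\OO(1)$, and let
$S$ and $R$ be the homogeneous coordinate rings of $\PP^\nu$ and $Y$. We
take $d$ so large that $R_d=\HH^0(Y,L)$. Fix $\rho_0$ such that all the
sheaves $\Omega^i_Y$ are $\rho_0$-regular. The word \emph{bounded} means
bounded independently of $d$ and of the family.

\subsubsection{Hilbert functions}
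Let $\Gamma\subset\PP^\nu$ be reduced, of pure dimension $r$ and of degree
at least $m$. For $e\ge m$ one has
\begin{equation}\label{hilb}
h_\Gamma(e)\ge\sum_{i=0}^{m-1}\binom{e-i+r}{r}.
\end{equation}
Indeed, if $r<\nu$, a general projection maps $\Gamma$ birationally onto a
hypersurface of the same degree in $\PP^{r+1}$. The case $r=\nu$ is clear.

The reduced equidimensional subschemes of degree at most $\Delta$ form a
family of finite type. So they have finitely many Hilbert polynomials, and
their ideal sheaves are $\rho$-regular for some $\rho=\rho(\Delta)$.
Together with \eqref{hilb}, this gives the properties of $h_r$ stated in
the introduction.

\subsubsection{Logarithmic forms}
Suppose that $T$ is affine and that $\phi$ lifts to
$f\colon T\to R_d\setminus\{0\}$. This is always the case locally. Let
$\Sigma$ be the sheaf of differential operators of order at most one on
$L$, which is an extension of $T_Y$ by $\OO_Y$. On $\Y_T$ consider
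$$\theta\colon P=\Sigma\oplus T_T\to L,\qquad
(\xi,\tau)\mapsto \xi f+\partial_\tau f .$$
This map is surjective because $\X_T$ is smooth. The symbol identifies its
kernel $E$ with $T_{\Y_T}(-\log\X_T)$. Hence
$$\Omega^p_{\Y_T,\X_T}=\Omega^p_{\Y_T}(\log\X_T)(-\X_T)
=\Lambda^pE^\vee\otimes L^{-1}.$$
For fixed $p$ and $t$, we write $G$ for the restriction of this bundle to
$Y_t=Y$.

\subsubsection{Multipliers}
Let $W\subset R_d\otimes\OO(T)$ be the submodule generated by $f$ and its
derivatives $\partial_\tau f$. It does not depend on the lift. Its value
$W_t\subset R_d$ at any point $t$ has codimension at most $c$.

A nonzero form $g\in R_a\otimes\OO(T)$ is a \emph{multiplier over $T$} if
$$g\cdot R_d\subset R_a\cdot W .$$
A \emph{multiplier at $t$} is a nonzero $g\in R_a$ with
$gR_d\subset R_aW_t$. A nonzero multiple of a multiplier is a multiplier.

\subsection{Four lemmas}
We state the lemmas here and prove them in Section \ref{prooflemmas}. The
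first one produces multipliers.

\begin{lemma}\label{squares}
Let $K$ be a $\C$-algebra which is a field or a discrete valuation ring.
Let $W\subset R_d\otimes K$ be a submodule whose quotient is generated by
$c$ elements, and let $1\le e\le d$. There is a direct summand
$I\subset R_e\otimes K$, of corank at most $2^\nu c$, such that
$g^2R_d\subset R_{2e}W$ for all $g\in I$.
\end{lemma}

Let $\Bs(I)$ be the common zero set of $I$ in $Y$, taken over an algebraic
closure of the residue field of $K$. Every reduced subscheme $\Gamma$ of
$\Bs(I)$ satisfies $h_\Gamma(e)\le2^\nu c$. By \eqref{hilb}, we obtain:
\begin{itemize}
\item[(B1)] if $2^\nu c<\binom{e+s+1}{s+1}$, then $\dim\Bs(I)\le s$;
\item[(B2)] if $c/d^r$ and $d/e$ are bounded and $d\gg0$, then
$\dim\Bs(I)\le r$, and the union of its $r$-dimensional components has
bounded degree.
\end{itemize}

The second lemma says that multipliers annihilate cohomology.

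\begin{lemma}\label{kill}
Let $g$ be a multiplier of degree $a$ over $T$. If $j\le N$ and
$m+pa\le d-p-\rho_0$, the map
$$g^p\colon\HH^j(\Y_T,\Omega^p_{\Y_T,\X_T}(m))\to
\HH^j(\Y_T,\Omega^p_{\Y_T,\X_T}(m+pa))$$
is zero, in both algebraic and analytic cohomology. If $g$ is a multiplier
at $t$, the same holds for $g^p\colon\HH^j(G(m))\to\HH^j(G(m+pa))$.
\end{lemma}

The last two lemmas turn a cohomology class into a section on a
subvariety, and such a section into a bound on $W_t$.

\begin{lemma}\label{koszul}
Let $V$ be a vector bundle on $Y$, and let $Z\subset Y$ be the complete
intersection of forms $u_0,\dots,u_q$ of degree $\ell$. Assume that
$\HH^i(V(a\ell))=0$ for $i<j$ and $0\le a\le q+1$. Then, functorially in
$V$,
$$\HH^{j-q-1}\bigl(Z,V((q+1)\ell)\bigr)\simeq
\{\alpha\in\HH^j(Y,V):u_0\alpha=\dots=u_q\alpha=0\}.$$
\end{lemma}

\begin{lemma}\label{green}
Let $\F$ be a torsion-free coherent sheaf on an integral subscheme
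$\Gamma\subset Y$. If $\HH^0(\F\otimes G)\ne0$, then
$$\dim W_t|_\Gamma\le1+(p+1)\max_ih^0(\F\otimes\Lambda^i\Sigma^\vee).$$
\end{lemma}

\subsection{Proof of the theorem}
We prove a more precise local statement.

\begin{prop}\label{local}
Fix $p$, $b$ and $1\le r\le N$. Let $d\gg0$, $c\le b\,d^r$ and $t\in T$.
\begin{enumerate}
\item $\HH^j(G(m))=0$ for $j\le q$ and $m\le d/2$.
\item If $\HH^{q+1}(G)\ne0$, there is an irreducible $r$-dimensional
subvariety $\Gamma_1\subset Y$ such that $\deg\Gamma_1$ and
$\dim W_t|_{\Gamma_1}$ are bounded.
\end{enumerate}
\end{prop}

\begin{proof}
For $p=0$ all these groups are zero by Kodaira vanishing, so let $p\ge1$.
Put $e=\lfloor d/(8pn^2)\rfloor$ and $\ell=2pe\le d/(4n^2)$. Let
$I\subset R_e$ be given by Lemma \ref{squares} for $W_t$. By (B2),
$\Bs(I)$ has codimension at least $q+1$ in $Y$, and the union $\Gamma$ of
its $r$-dimensional components has bounded degree. Fix a bounded $\rho$
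such that every union of components of $\Gamma$ has $\rho$-regular ideal
sheaf.

\emph{Step 1: passing to a complete intersection.}
For general $g_0,\dots,g_q\in I$, the forms $g_i^{2p}$ of degree $\ell$
define a complete intersection $Z$ of dimension $r$. Put
$m_j=d-p-\rho_0-(j+1)n\ell$. We claim that
\begin{equation}\label{iso}
\HH^j(G(m))\simeq\HH^{j-q-1}\bigl(Z,G(m+(q+1)\ell)\bigr)
\qquad(0\le j\le q+1,\ m\le m_j).
\end{equation}
We argue by induction on $j$. For $i<j$, the claim says that
$\HH^i(G(m))=0$ whenever $m\le m_j+n\ell$. So Lemma \ref{koszul} applies
to $V=G(m)$ for $m\le m_j$. By Lemma \ref{kill}, the $g_i^{2p}$ annihilate
all of $\HH^j(G(m))$. This proves \eqref{iso}. Since $m_j\ge d/2$ for
$d\gg0$, assertion (1) follows.

Now assume $\HH^{q+1}(G)\neq0$. By \eqref{iso} for $m=0$ and $m=\ell$, and
by Lemma \ref{kill}, there is a nonzero section
$\sigma\in\HH^0(Z,G((q+1)\ell))$ such that
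$$g^{2p}\sigma=0\qquad\text{for all }g\in I .$$
The scheme $Z$ has no embedded points, so a section of a vector bundle on
$Z$ vanishes as soon as it vanishes at the generic points. In particular,
the support of $\sigma$ is a nonempty union of components of $\Gamma$.

\emph{Step 2: bounding the multiplicities.}
Choose linear forms $x_0,\dots,x_r$ with no common zero on $\Gamma$. They
are algebraically independent on each component. Since $d/e$ and $c/d^r$
are bounded, there is a bounded $\lambda$ such that
$\sum_{i=0}^\lambda\binom{e-i\rho+r}{r}>2^\nu c$ for $d\gg0$.

Let $u\in R_\rho$ vanish on $\Gamma$. By counting dimensions, we find
polynomials $a_i\in\C[x_0,\dots,x_r]_{e-i\rho}$, not all zero, such that
$g=\sum_{i=0}^\lambda a_iu^i$ lies in $I$. Let $i$ be the first index with
$a_i\ne0$. Then $g=u^iv$ with $v\equiv a_i\bmod u$, so $v$ is invertible
at the generic points of $\Gamma$. From $g^{2p}\sigma=0$ we get
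$u^{2p\lambda}\sigma=0$.

By polarization, every product of $2p\lambda$ such forms $u$ annihilates
$\sigma$. Multiply $\sigma$ by a longest product which does not annihilate
it. The result is a nonzero section annihilated by the ideal sheaf of
$\Gamma$. Choose a component $\Gamma_1$ of its support, and multiply
further by a form of degree $\rho$ which vanishes on the other components
of $\Gamma$ but not on $\Gamma_1$. We obtain a nonzero section of
$G((q+1)\ell+a)|_Z$, with $a$ bounded, which is annihilated by the ideal
sheaf of $\Gamma_1$.

\emph{Step 3: conclusion.}
The sheaf
\begin{equation}\label{ext}
\F_{\Gamma_1}={\mathcal E}xt^{q+1}_Y(\OO_{\Gamma_1},\OO_Y)\simeq
{\mathcal H}om\bigl(\OO_{\Gamma_1},\OO_Z((q+1)\ell)\bigr)
\end{equation}
is torsion-free on $\Gamma_1$. Step 2 shows that
$\HH^0(\F_{\Gamma_1}(a)\otimes G)\neq0$.

The isomorphism \eqref{ext} holds for any complete intersection of
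codimension $q+1$ containing $\Gamma_1$. Apply it to a complete
intersection $Z'$ of forms of degree $\rho$. It gives an embedding
$\F_{\Gamma_1}\subset\OO_{Z'}((q+1)\rho)$. Moreover,
$\Lambda^i\Sigma^\vee$ is an extension of $\Omega^{i-1}_Y$ by
$\Omega^i_Y$. The Koszul resolution of $\OO_{Z'}$ now shows that
$h^0(\F_{\Gamma_1}(a)\otimes\Lambda^i\Sigma^\vee)$ is bounded. By Lemma
\ref{green}, so is $\dim W_t|_{\Gamma_1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $d\gg0$ and $c\le h_r(d)$, and suppose that $\HH^j(G)\neq0$ for some
$j\le q+1$. Then there is an irreducible $\Gamma_1$ of dimension $r$ with
$\dim W_t|_{\Gamma_1}\le C'$, where $C'$ is bounded. For $r\le N$ this is
Proposition \ref{local}. For $r=N+1$ it is Lemma \ref{green} with
$\F=\OO_Y$. Hence
$$c\ge h_{\Gamma_1}(d)-\dim W_t|_{\Gamma_1}\ge h_r(d)-C'.$$
Take $C>C'$, and so large that $h_r(d)-C<0$ for the finitely many
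remaining values of $d$. This proves the fibrewise vanishing. By
cohomology and base change, the direct images of $\Omega^p_{\Y_T,\X_T}$ on
$T$ vanish in degrees at most $q+1$. The Leray spectral sequence gives the
global statement.
\end{proof}

\subsection{Proof of the lemmas}\label{prooflemmas}

\begin{proof}[Proof of Lemma \ref{squares}]
Let $A$ be a graded quotient of a polynomial ring in $\nu+1$ variables
over a field. We first recall that
$$(k+1)\dim A_{k+1}\le(k+\nu+1)\dim A_k.$$
By passing to an initial ideal, we may assume that $A$ is defined by
monomials. Count the pairs consisting of a nonzero monomial of degree
$k+1$ and a variable dividing it, weighted by the exponent of that
variable. The total is the left side. Dividing the monomial by the
variable shows that it is at most the right side. It follows that
$$\dim A_{d+e}\le\dim A_d\prod_{i=1}^\nu\frac{d+e+i}{d+i}
\le2^\nu\dim A_d.$$

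Now let $A=(R\otimes K)/(W)$. By the inequality above and Nakayama's
lemma, $A_{d+e}$ is generated by $c'\le2^\nu c$ elements. Choose a basis
$(v_i)$ of $R_d$ and indeterminates $y=(y_i)$. Let $K'$ be the
localization of $K[y]$ at the ideal generated by the maximal ideal of $K$.
It is again a field or a discrete valuation ring. Put $v=\sum y_iv_i$. The
map
$$R_e\otimes K'\to A_{d+e}\otimes_KK',\qquad g\mapsto gv,$$
lifts to a map to $(K')^{c'}$. The image of the lift is free, so its
kernel $I'$ is a direct summand of corank at most $c'$.

Let $g,h\in I'$, so that $gv=hv=0$ in $A\otimes_KK'$. Differentiating the
relation $gv=0$ gives $gv_i=-(\partial g/\partial y_i)v$. Therefore
$$hg\,v_i=-(\partial g/\partial y_i)\,hv=0\qquad\text{for all }i.$$
Write these finitely many identities for $g$ and $h$ in a basis of $I'$,
and specialize $y$ to a general complex point. The denominators remain
units, and the basis remains independent over the residue field. The span
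$I$ of the specialized basis has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{kill}]
Let $E^+$ be the kernel of the map $P\oplus(S_d\otimes\OO)\to L$ given by
$\theta$ and by evaluation. It contains $E$. The module $W$ is the image
under $\theta$ of the sections of $\OO_T\oplus T_T$, viewed as sections of
$P$. Since $g$ is a multiplier, there is therefore a map
$\gamma\colon S_d\otimes\OO\to P(a)$ with $\theta(\gamma(v))=gv$. The map
$(x,v)\mapsto gx+\gamma(v)$ sends $E^+$ to $E(a)$, and it restricts to
multiplication by $g$ on $E$. Dualizing and taking exterior powers, we see
that $g^p$ factors as
$$\Lambda^pE^\vee(m-d)\to\Lambda^p(E^+)^\vee(m+pa-d)\to
\Lambda^pE^\vee(m+pa-d).$$
For a multiplier at $t$, the same factorization exists on $Y_t$.

By base change and the Leray spectral sequence, it is enough to show that
the middle bundle has no cohomology in degrees $j\le N$ on any fibre. By
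Serre duality this means that
$$\HH^i(Y_t,\Lambda^pE^+\otimes\omega_Y(m'))=0\qquad
\text{for }i>0,\ m'\ge p+\rho_0 .$$
Let $M$ be the kernel of $S_d\otimes\OO_{\PP^\nu}\to\OO_{\PP^\nu}(d)$. Its
defining sequence shows that it is $1$-regular. On $Y_t$ there is an exact
sequence $0\to M|_Y\to E^+\to P\to0$. Hence $\Lambda^pE^+\otimes\omega_Y$
has a filtration whose quotients are sums of sheaves
$\Lambda^iM\otimes\Omega_Y^l$ with $i\le p$.

On projective space, the tensor product of a $1$-regular vector bundle and
a $k$-regular coherent sheaf is $(k+1)$-regular
\cite[Proposition 1.8.9]{laz}. Since $\Lambda^iM$ is a direct summand of
$M^{\otimes i}$, all these quotients are $(p+\rho_0)$-regular. The
vanishing follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{koszul}]
The Koszul complex $V\to V(\ell)^{q+1}\to\dots\to V((q+1)\ell)$ has
cohomology only in degree $q+1$. It gives a spectral sequence
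$$E_1^{a,i}=\HH^i(V(a\ell))^{\binom{q+1}{a}}\ \Longrightarrow\
\HH^{a+i-q-1}\bigl(Z,V((q+1)\ell)\bigr).$$
The rows $i<j$ vanish, so the abutment in total degree $j$ is $E_2^{0,j}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{green}]
Exterior product with $\theta$ embeds $G$ as a subbundle of
$\Lambda^{p+1}P^\vee|_{Y_t}$. So there is a nonzero
$\sigma\in\HH^0(\F\otimes\Lambda^{p+1}P^\vee)$ with
$\theta\wedge\sigma=0$. Put $B_i=\HH^0(\F\otimes\Lambda^i\Sigma^\vee)$.
The components of $\sigma$ are linear maps
$\sigma_i\colon\Lambda^{p+1-i}T_{T,t}\to B_i$.

Let $i$ be the least index with $\sigma_i\neq0$, and put $j=p+1-i$. The
component of $\theta\wedge\sigma=0$ of degree $i$ in $\Sigma^\vee$ reads
$$\sum_{a=0}^j(-1)^a\,\partial_{\tau_a}f\cdot
\sigma_i(\tau_0,\dots,\widehat{\tau_a},\dots,\tau_j)=0 .$$
Fix $\tau_1,\dots,\tau_j$ with $\beta=\sigma_i(\tau_1,\dots,\tau_j)\ne0$.
For every $\tau_0$, the section $\partial_{\tau_0}f\cdot\beta$ lies in the
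fixed space $\sum_{a\ge1}\partial_{\tau_a}f\cdot B_i$, which has dimension
at most $j\dim B_i$. Multiplication by $\beta$ is injective on
$\HH^0(\Gamma,L)$, because $\F$ is torsion-free. Since $W_t$ is spanned by
$f$ and its derivatives, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{support}}\label{secsupport}

\subsection{The complement of one multiplier}

\begin{prop}\label{one}
Let $d\gg0$, let $T$ be affine with a lift $f$, and let $g$ be a
multiplier over $T$ of degree $a\le d/(4n^2)$. Let $U_g\subset\Y_T$ be the
open set where $g\neq0$. Then $\HH^k(U_g,U_g\cap\X_T)=0$ for $k\le2N$.
\end{prop}

\begin{proof}
Write $\Y$, $\X$, $U$ for $\Y_T$, $\X_T$, $U_g$. Let $D$ be the divisor of
$g$, and put $H=\HH^k(U,U\cap\X,\C)$. Since $U$ and $U\cap\X$ are smooth,
the weights of $H$ are at least $k-1$. We shall prove that $F^{k-N}H=0$.
By Hodge symmetry, the weights of $H$ are then at most $2(k-N-1)<k-1$, so
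$H=0$.

\emph{Step 1: currents with poles of bounded order.}
We work in the analytic topology. Put $w=\dim\Y$. The Serre dual of
$\Omega^p_{\Y,\X}(mD)$ is $\Omega^{w-p}_\Y(\log\X)(-mD)$. Let $\T_m$ be
the space of compactly supported smooth $(0,\bullet)$-forms with values in
$\Omega^\bullet_\Y(\log\X)(-mD)$. We view its elements as ordinary forms
on the complement of $\X\cup D$. Then
$$\T_{m+1}\subset\T_m,\qquad\bar\partial\T_m\subset\T_m,\qquad
\partial\T_{m+1}\subset\T_m .$$

The topological dual of $\T_m$ is $\D_m=\bigoplus\D_m^{p,j}$, where
$\D_m^{p,j}$ is the space of $(0,j)$-currents with values in the vector
bundle $\Omega^p_{\Y,\X}(mD)\simeq\Omega^p_{\Y,\X}(ma)$. Transposition,
with the usual signs, gives transition maps $\D_m\to\D_{m+1}$ and
operators ${\rm d}=\partial+\bar\partial\colon\D_m\to\D_{m+1}$. These
commute with the transition maps and satisfy ${\rm d}^2=0$.

The complex $(\D_m^{p,\bullet},\bar\partial)$ computes the cohomology of
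$\Omega^p_{\Y,\X}(ma)$, and the transition map is multiplication by $g$.
Since $2n^2a\le d/2$, Lemma \ref{kill} gives the following.
\begin{itemize}
\item[$(*)$] Let $j\le N$, $p\le2N$ and $m+p\le2n^2$. Then every
$\bar\partial$-closed element of $\D_m^{p,j}$ becomes
$\bar\partial$-exact in $\D_{m+p}$.
\end{itemize}

Over $U$ the index $m$ plays no role. There, ${\rm d}$ extends the usual
differential of smooth forms with values in $\Omega^\bullet_{\Y,\X}$. This
follows from Stokes' formula, because the product of such a form with a
test form is smooth. By the Dolbeault lemma for currents, the resulting
complex of currents on $U$ computes the hypercohomology of
$\Omega^\bullet_{\Y,\X}|_U$, which is $\HH^\bullet(U,U\cap\X,\C)$.

\emph{Step 2: a representative with a simple pole.}
Choose a proper morphism $\mu\colon\Y'\to\Y$ which is an isomorphism over
$U$, with $\Y'$ smooth. Put $D'=\mu^{-1}(D)_{\rm red}$, and let $\X'$ be
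the closure of $U\cap\X$ in $\Y'$. We may assume that $\X'$ is smooth and
that $\X'+D'$ has normal crossings. We may also assume that this remains
true, together with the boundary, on a smooth compactification of $\Y'$.

The Hodge filtration of $H$ is induced by the filtration by degree on the
logarithmic de Rham complex of the compactified pair \cite{deligne}.
Restrict this complex to $\Y'$ and take Dolbeault resolutions. We find
that any class in $F^{k-N}H$ is represented by a closed form
$\alpha'=\sum_{j\le N}\alpha'_j$, where $\alpha'_j$ is a smooth
$(0,j)$-form on $\Y'$ with values in
$\Omega^{k-j}_{\Y'}(\log(\X'+D'))(-\X')$.

For $\psi\in\T_1$, the form $\mu^*\psi$ has compact support and takes
values in $\Omega^\bullet_{\Y'}(\log(\X'+D'))(-D')$. Hence
$\alpha'\wedge\mu^*\psi$ takes values in
$$\Omega^\bullet_{\Y'}(\log(\X'+D'))(-\X'-D')\subset\Omega^\bullet_{\Y'},$$
so it is a smooth compactly supported form. Thus
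$\psi\mapsto\int_{\Y'}\alpha'\wedge\mu^*\psi$ defines a current
$$\alpha\in\bigoplus_{j\le N}\D_1^{k-j,j}.$$
By Stokes' formula on $\Y'$, we have ${\rm d}\alpha=0$ in $\D_2$. The
restriction of $\alpha$ to $U$ represents the given class.

\emph{Step 3: removing the components.}
Suppose that $\alpha\in\bigoplus_{i\le j}\D_m^{k-i,i}$, with
$j\le\min(k,N)$, and that ${\rm d}\alpha=0$ in $\D_{m+1}$. Put $p=k-j$.
The component $\alpha^{p,j}$ is $\bar\partial$-closed in $\D_{m+1}$. By
$(*)$ it equals $\bar\partial\beta$ in $\D_{m+p+1}$, where $\beta$ has
type $(p,j-1)$, and $\beta=0$ if $j=0$. Then $\alpha-{\rm d}\beta$
satisfies the same hypotheses, with $(j,m)$ replaced by $(j-1,m+p+2)$.

Start from the current of Step 2, for which $m=1$. There are at most $n$
steps, and each raises $m$ by at most $k+2\le2n$. So $(*)$ applies every
time, and $\alpha$ becomes exact in $\D_{2n^2+1}$. Restricting to $U$
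shows that the given class is zero.
\end{proof}

\subsection{Gluing}

\begin{lemma}\label{glue}
Let $d\gg0$. Let $U\subset\Y_T$ be a union of sets $U_g$, where each $g$
is a multiplier of degree at most $d/(8n^3)$ over some affine open subset
of $T$. Then $\HH^k(U,U\cap\X_T)=0$ for $k\le2N$.
\end{lemma}

\begin{proof}
Finitely many of the $U_g$ cover $U$. An intersection of at most $2N+1$ of
them is the open set defined by the product of the forms, over the
intersection of their domains. This product is a multiplier of degree at
most $d/(4n^2)$. By Proposition \ref{one}, the Mayer--Vietoris spectral
sequence of the covering has $E_1^{i,j}=0$ for $i+j\le2N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
Put $e=\lfloor d/(20n^3)\rfloor$. Let $Z$ be the complement of the union
of all the $U_g$, where $g$ is a multiplier of degree $2e$ over an affine
open subset of $T$. Lemma \ref{glue} gives the vanishing.

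Choose $\varepsilon>0$ such that
$2^\nu\varepsilon d^{s+1}<\binom{e+s+1}{s+1}$ for $0\le s\le N$ and
$d\gg0$. Let $\eta$ be a point of codimension at most one of the scheme
$T$. Apply Lemma \ref{squares} with $K=\OO_{T,\eta}$. The squares of the
nonzero elements of $I$ are multipliers near $\eta$. So the geometric
fibre of $Z$ over $\eta$ lies in $\Bs(I)$, and it has dimension at most
$s$ by (B1). The closed set $\{t:\dim Z_t>s\}$ therefore has codimension
at least two.
\end{proof}

\section{Proof of Theorem \ref{algebraic}}

\subsection{Restriction to open subsets of the base}
The next lemma is Nori's weight argument, with supports.

\begin{lemma}\label{purity}
Assume that $\HH^j(Y_t,\Omega^p_{\Y_T,\X_T}|_{Y_t})=0$ for all $t$, all
$p\le k$ and all $j<j_0$. Let $B\subset T$ be closed, of codimension at
least $m\ge0$. Then every Hodge type $(a,a')$ occurring in
$\HH^k_{Y\times B}(\Y_T,\X_T)$ satisfies
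$$a,a'\le k-j_0-m\qquad\text{and}\qquad a+a'\ge k-1.$$
\end{lemma}

\begin{proof}
The cohomology in degree $i$ of a smooth variety, with supports in a
closed subset, has weights at least $i$. The sequence of the pair then
gives the second inequality.

By assumption, the derived direct image of $\Omega^p_{\Y_T,\X_T}$ on $T$
is locally a complex of free modules placed in degrees at least $j_0$. The
local cohomology of $\OO_T$ along $B$ vanishes in degrees less than $m$.
Hence $\HH^j_{Y\times B}(\Y_T,\Omega^p_{\Y_T,\X_T})=0$ for $j<j_0+m$ and
$p\le k$. It follows that
$${\mathbb H}^k_{Y\times B}(\Y_T,\Omega^{\ge a}_{\Y_T,\X_T})=0
\qquad\text{for }a>k-j_0-m.$$

The image of this group in $\HH^k_{Y\times B}(\Y_T,\X_T,\C)$ contains
$F^a$. Indeed, the mixed Hodge structure is computed from the logarithmic
de Rham complexes of compatible compactifications of four smooth
varieties: $\Y_T$, $\X_T$, and their restrictions over $T\setminus B$.
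Restriction of logarithmic forms to these four varieties preserves the
filtration by degree. So $F^a=0$ for $a>k-j_0-m$, and Hodge symmetry gives
the first inequality.
\end{proof}

Let $C$ be a constant valid in Theorem \ref{vanishing} for all $r$ and all
$p\le2N$. Suppose that $1\le r\le N$ and $c\le h_{r+1}(d)-C$. Then the
lemma applies with $j_0=q+1$. Taking $m=0$ and $m=1$, we obtain:
\begin{itemize}
\item[(R1)] $\HH^k(\Y_T,\X_T)$ is zero for $k\le2q$, and is pure of type
$(q,q)$ for $k=2q+1$;
\item[(R2)] restriction to a dense open subset of $T$ is bijective on
$\HH^{2q+1}(\Y_T,\X_T)$ and injective on $\HH^{2q+2}(\Y_T,\X_T)$.
\end{itemize}

Next, let $Z\subset\Y_T$ be any closed subset with
$\HH^k(\Y_T\setminus Z,\X_T\setminus Z)=0$ for $k\le2N$. In that range
$\HH^k_Z(\Y_T,\X_T)=\HH^k(\Y_T,\X_T)$, so there is an exact sequence of
mixed Hodge structures
\begin{multline}\label{les}
\HH^{k-1}_Z(\Y_T)\to\HH^{k-1}_{Z\cap\X_T}(\X_T)\to\HH^k(\Y_T,\X_T)\\
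\to\HH^k_Z(\Y_T)\to\HH^k_{Z\cap\X_T}(\X_T).
\end{multline}

\subsection{Proof of (1) and (2)}
For $q=0$ the group vanishes by the Lefschetz hyperplane theorem, so we
assume $r\le N-1$. Take $\varepsilon$ as in Theorem \ref{support}, with
$\varepsilon<1/n!$, and let $c\le\varepsilon d^{r+2}$. Let $Z$ be given by
Theorem \ref{support} for $s=r+1$.

By Theorem \ref{vanishing} for $r+2$, Lemma \ref{purity} applies with
$j_0=q$. With $m=2$, it shows that removing a closed subset of codimension
at least two from $T$ is injective on $\HH^{2q+1}(\Y_T,\X_T)$. Since
cycles extend by taking closures, we may assume that all the fibres of $Z$
have dimension at most $r+1$. Each component $Z_i$ of $Z\cap\X_T$ then has
codimension $c_i\ge q-1$ in $\X_T$.

The weights of $\HH^{2q+1}_Z(\Y_T)$ are at least $2q+1$. By \eqref{les},
$W_{2q}\HH^{2q+1}(\Y_T,\X_T)$ is therefore a quotient of
$W_{2q}\HH^{2q}_{Z\cap\X_T}(\X_T)$. The latter is the lowest weight part
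of a Borel--Moore homology group of $Z\cap\X_T$. By
\cite[\S7]{jannsen}, it is a quotient of
$$\bigoplus_i\HH^{2q-2c_i}(\overline Z_i)(-c_i),$$
where $\overline Z_i$ is a smooth projective compactification of a
quasi-projective resolution of $Z_i$. The map is restriction to the
resolution followed by push-forward.

This direct sum is a polarizable Hodge structure, so every Hodge class of
the quotient lifts to a Hodge class. Since $2q-2c_i\le2$, the lift is
algebraic by the Lefschetz theorem on $(1,1)$-classes. This proves (1).

Assertion (2) follows from (1) and (R1), because
$h_{r+1}(d)\le\varepsilon d^{r+2}$ for $d\gg0$.
\qed

\subsection{Proof of (3)}
We need two more lemmas. In both of them $1\le r\le N$, the real number
$b$ is fixed, and $c\le b\,d^r/r!$.

\begin{lemma}\label{degree}
Fix $\Delta$ and let $d\gg0$. Consider the hypersurfaces $X$ for which
there is a reduced $\Gamma\subset Y$ of pure dimension $r$ with
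$$b<\deg\Gamma\le\Delta,\qquad\text{and}\qquad
\Gamma\subset X\ \text{ or }\ \Gamma\cap X\subset{\rm Sing}\,\Gamma.$$
They form a set of codimension greater than $b\,d^r/r!$. In particular,
$X_t$ is not in this set for general $t\in T$.
\end{lemma}

\begin{proof}
Fix $\Gamma$, and let $f$ be an equation of $X$. In the first case
$f|_\Gamma=0$. In the second case, consider the divisor of $f$ on the
normalization of a component of $\Gamma$. It is effective, of given
degree, and supported on the finitely many prime divisors lying over
${\rm Sing}\,\Gamma$. There are only finitely many such divisors.

So in both cases $f|_\Gamma$ lies in a finite union of vector spaces of
dimension at most $\Delta$. This imposes at least $h_\Gamma(d)-\Delta$
conditions on $f$. Since $\Gamma$ moves in a family of finite type, the
codimension is at least $(\lfloor b\rfloor+1)d^r/r!-O(d^{r-1})$. The last
assertion holds because $\phi(T)$ has codimension at most $c$.
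\end{proof}

\begin{lemma}\label{enlarge}
Let $d\gg0$. Let $Z_0\subset\Y_T$ be a closed subset whose general fibre
is empty, or is of pure dimension $r$ and degree at most $b$. After
shrinking $T$, there is a closed subset $Z\supset Z_0$ such that:
\begin{itemize}
\item the fibres of $Z$ have dimension at most $r$;
\item the $r$-dimensional part of its general fibre has bounded degree;
\item the sequence \eqref{les} is exact for $k\le2N$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{squares} with $K=\C(T)$ and
$e=\lfloor d/(20n^3)\rfloor$, and let $(g_i)$ be a basis of $I$. Choose
nonzero forms $u_j$ over $K$, of bounded degree, which define the generic
fibre of $Z_0$. After shrinking $T$, the products $g_i^2u_j$ are
multipliers over $T$, of degree at most $d/(8n^3)$. Let $Z$ be their
common zero set. Its generic fibre is the union of $\Bs(I)$ and of the
generic fibre of $Z_0$. After shrinking $T$ again, the assertions follow
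from (B2) and Lemma \ref{glue}.
\end{proof}

We now prove (3). Call \emph{small} the subvarieties of $\X_T$ described
in that statement. The sum of the degrees of their general fibres is at
most $b$. Otherwise some finite union of them would have degree in
$(b,2b]$, which contradicts Lemma \ref{degree}. Let $Z_0$ be their union.

By (R2) we may shrink $T$, so we may take $Z$ as in Lemma \ref{enlarge}.
Since $Z$ has codimension at least $q+1$ in $\Y_T$, the groups
$\HH^{2q}_Z(\Y_T)$ and $\HH^{2q+1}_Z(\Y_T)$ vanish. Hence \eqref{les}
gives
$$\HH^{2q}_{Z\cap\X_T}(\X_T)\simeq\HH^{2q+1}(\Y_T,\X_T).$$
A basis of the left side is given by the components of $Z\cap\X_T$ of
codimension $q$ in $\X_T$. These include all the small subvarieties.
Conversely, each such component dominates $T$ and its general fibre has
bounded degree, so it is small by Lemma \ref{degree}.
\qed

\section{Proof of Theorem \ref{exact}}

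Put $b=\deg Y+\frac12$. A general $r$-dimensional linear section $\Gamma$
of $Y$ is smooth of degree $\deg Y$. Since $2r\le N$, it lies on a smooth
hypersurface of degree $d$ (see Section \ref{secglobal}). So for $d\gg0$
$$\codim\Lambda_{2q+1}\le\codim\Lambda_{2q}\le h_\Gamma(d)\le b\,d^r/r!.$$
The results of the previous section therefore apply to all the families
considered below.

\subsection{Vanishing below the bound}
Let $c<\codim\Lambda_k$, and suppose that $\HH^{k+1}(\Y_T,\X_T)\ne0$. The
general $X_t$ is smooth, by generic smoothness. We show that it lies in
$\Lambda_k$. This is a contradiction, because $\phi(T)$ has codimension at
most $c$.

For $k=2q$, this follows from Theorem \ref{algebraic}(3). Let $k=2q+1$. By
(R2) we may shrink $T$ and take $Z$ as in Lemma \ref{enlarge}, with $Z_0$
empty. If some component of $Z$ of codimension $q+1$ in $\Y_T$ lies in
$\X_T$, then the general $X_t$ lies in $\Lambda_{2q}$ by Lemma
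\ref{degree}.

Otherwise $Z\cap\X_T$ has codimension at least $q+1$ in $\X_T$, and
\eqref{les} gives
$$\HH^{2q+2}(\Y_T,\X_T)=\ker\bigl(\HH^{2q+2}_Z(\Y_T)\to
\HH^{2q+2}_{Z\cap\X_T}(\X_T)\bigr).$$
The two groups on the right are the groups of cycles of codimension $q+1$
with the given supports, and the map is intersection with $\X_T$. So there
is a nonzero cycle $z$ supported on $Z$ with $z\cdot\X_T=0$.

For general $t$, the $r$-cycle $z_t$ is nonzero, meets $X_t$ properly, and
satisfies $z_t\cdot X_t=0$. Its support $\Gamma_t$ has bounded degree. For
cancellation to occur, each component of $\Gamma_t\cap X_t$ must lie on at
least two components of $\Gamma_t$. Thus
$\Gamma_t\cap X_t\subset{\rm Sing}\,\Gamma_t$. Lemma \ref{degree} gives
$\deg\Gamma_t\le\deg Y$, so $X_t\in\Lambda_{2q+1}$.

\subsection{Nonvanishing at the bound}
Choose a smooth irreducible locally closed subset of $\Lambda_k$ of
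maximal dimension. Over a suitable connected $T$, \'etale over this
subset, the subvarieties or cycles in the definition of $\Lambda_k$ form
an algebraic family. The corank of $T$ is $\codim\Lambda_k$.

Suppose first that we have a family of subvarieties of the $X_t$. Then
$\HH^{2q+1}(\Y_T,\X_T)\ne0$ by Theorem \ref{algebraic}(3). The family
pulled back to $T\times\C^*$ has the same corank, and its relative
$\HH^{2q+2}$ is nonzero by the K\"unneth formula.

Suppose next that $k=2q+1$ and that we have a family of cycles. After
shrinking $T$, it gives a nonzero cycle $z$ of codimension $q+1$ on $\Y_T$
with $z\cdot\X_T=0$. Apply Lemma \ref{enlarge} to its support. The class
of $z$ in $\HH^{2q+2}_Z(\Y_T)$ is nonzero, and its image in
$\HH^{2q+2}_{Z\cap\X_T}(\X_T)$ is zero. By \eqref{les},
$\HH^{2q+2}(\Y_T,\X_T)\ne0$.
\qed

\subsection{Projective space}
For $Y=\PP^{N+1}$, both $\Lambda_{2q}$ and $\Lambda_{2q+1}$ consist of the
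smooth hypersurfaces containing a linear space of dimension $r$. By Lemma
\ref{degree} with $b=3/2$, the general member contains only one such
space. The Grassmannian has dimension $(r+1)(q+1)$, so the codimension is
$\binom{d+r}{r}-(r+1)(q+1)$.

\section{Proof of Theorem \ref{examples}}

\subsection{Proof of (1)}
Choose an irreducible $\Gamma$ of dimension $r$ with
$h_\Gamma(d)=h_r(d)$, and let $I_\Gamma\subset R$ be its ideal. Its degree
is bounded, by \eqref{hilb}. Let $W_0\subset R_d$ be a subspace of
dimension $r+1$ without base points on $\Gamma$, and put
$T=((I_\Gamma)_d\oplus W_0)\setminus\{0\}$. For $d\gg0$ this linear system
has no base points, so $\X_T$ is smooth. The corank is at most $h_r(d)$.

Let $t\in T$ be a form lying in $I_\Gamma^2$. Along $\Gamma\times\{t\}$
the map $\theta$ vanishes on $\Sigma$ and on $(I_\Gamma)_d$. Hence
$$E|_\Gamma=\Sigma|_\Gamma\oplus M_0\oplus
\bigl((I_\Gamma)_d\otimes\OO_\Gamma\bigr),$$
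where $M_0=\ker(W_0\otimes\OO_\Gamma\to L|_\Gamma)$ has rank $r$ and
determinant $L^{-1}|_\Gamma$. Since $p\ge(q+1)+r$ and $d\gg0$, the bundle
$G|_\Gamma$ has $\Lambda^{q+1}\Sigma^\vee|_\Gamma$ as a direct summand. So
it contains $\Omega^{q+1}_Y|_\Gamma$ as a subbundle.

In the notation of \eqref{ext}, the sheaf
$\F_\Gamma\otimes\Omega_Y^{q+1}={\mathcal H}om(\Omega^r_Y,\omega_\Gamma)$
has a nonzero section, namely the fundamental class of $\Gamma$. Thus
$\HH^0(\F_\Gamma\otimes G)\ne0$. Let $Z'\supset\Gamma$ be a complete
intersection of $q+1$ forms of bounded degree $\rho$. By \eqref{ext},
$\HH^0(Z',G((q+1)\rho))\neq0$. This group embeds in $\HH^{q+1}(G)$, by
Lemma \ref{koszul} and Proposition \ref{local}(1).
\qed

\subsection{Proof of (2)}\label{secglobal}
Let ${\mathcal I}$ be the ideal sheaf of $\Gamma$. For $d\gg0$ the sheaves
${\mathcal I}(d)$ and ${\mathcal I}^2(d)$ are globally generated, and
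$\HH^0({\mathcal I}(d))$ surjects onto
$Q=\HH^0(({\mathcal I}/{\mathcal I}^2)(d))$. The conormal bundle has rank
$q+1>r$, so the nowhere vanishing sections form a dense open subset
$Q^\circ\subset Q$.

For a smooth connected variety $B$ with a morphism to $Q^\circ$, put
$$T=B\times_Q\HH^0({\mathcal I}(d)),\qquad\Gamma_T=\Gamma\times T .$$
Every $X_t$ contains $\Gamma$ and is smooth along it. The open set
$\Y_T\setminus\Gamma_T$ is an affine bundle over
$(Y\setminus\Gamma)\times B$, and $\X_T\setminus\Gamma_T$ is an affine
subbundle of corank one. So $\X_T$ is smooth, and hence so is the general
$X_t$. Moreover the inclusion of these two bundles is a homotopy
equivalence. Therefore \eqref{les} is exact for $Z=\Gamma_T$ and all $k$.
By the Thom isomorphisms it reads
$$\HH^{j-2}(\Gamma\times T)(-q-1)\xrightarrow{\ c_1(L)\ }
\HH^j(\Gamma\times T)(-q)\to\HH^{2q+j+1}(\Y_T,\X_T).$$
The image of the first map restricts to zero on $\{y\}\times T$, for
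$y\in\Gamma$. Hence cup product with $[\Gamma_T]$ is an injective morphism
of mixed Hodge structures
\begin{equation}\label{inj}
\HH^j(T)(-q)\hookrightarrow\HH^{2q+j}(\X_T)_v .
\end{equation}

Let $A$ be an abelian variety of dimension $j=p-q$. We use one of the
following two choices of $B$.
\begin{itemize}
\item Take $B=Q^\circ\times A$. Then the corank is $h_\Gamma(d)$.
\item Take an affine hyperplane of $Q$ not containing $0$. Inside it,
choose a hypersurface birational to the product of $A$ and an affine
space. Let $B$ be the intersection of $Q^\circ$ with the smooth locus of a
general translate of this hypersurface within the hyperplane. Then $\phi$
is a locally closed embedding, of codimension $h_\Gamma(d)+1$.
\end{itemize}

In both cases a holomorphic volume form of $A$ pulls back to a nonzero
holomorphic form on a smooth compactification of $T$. It defines a nonzero
class in $F^jW_j\HH^j(T,\C)$. By \eqref{inj} we get a nonzero class in
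$F^pW_{p+q}\HH^{p+q}(\X_T,\C)_v$.

For $d\gg0$, Theorem \ref{vanishing} applies to this family with $r+1$ in
place of $r$, for forms of every degree up to $p+q+1$. Apply Lemma
\ref{purity} with $k=p+q+1$, $j_0=q+1$ and $m=1$. It shows that the kernel
of restriction to a dense open subset of $T$ has $F^p=0$. So our class
remains nonzero over every dense open subset, and we may replace $T$ by
any such subset over which the hypersurfaces are smooth.

Finally, $F^p\HH^{p+q+1}(\Y_T,\X_T,\C)$ lies in the image of
${\mathbb H}^{p+q+1}(\Y_T,\Omega^{\ge p}_{\Y_T,\X_T})$. Hence
$\HH^i(\Y_T,\Omega^{p+q+1-i}_{\Y_T,\X_T})\neq0$ for some $i\le q+1$.
Theorem \ref{vanishing} for $r+1$ excludes $i\le q$, so
$\HH^{q+1}(\Y_T,\Omega^p_{\Y_T,\X_T})\ne0$.
\qed

\begin{thebibliography}{99}

\bibitem{aguilar} R. Aguilar, \emph{Infinitesimal invariants of mixed
Hodge structures II: Log Clemens conjecture and log connectivity},
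arXiv:2601.11810.

\bibitem{AS} M. Asakura and S. Saito, \emph{Generalized Jacobian rings for
open complete intersections}, arXiv:math/0203147.

\bibitem{bouali} J. Bouali, \emph{Some results on the higher Abel Jacobi
map for open varieties}, arXiv:1611.06375.

\bibitem{deligne} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ.
Math. IH\'ES 40 (1971), 5--57, and 44 (1974), 5--77.

\bibitem{DD} P. Deligne and A. Dimca, \emph{Filtrations de Hodge et par
l'ordre du p\^ole pour les hypersurfaces singuli\`eres}, Ann. Sci. \'Ecole
Norm. Sup. 23 (1990), 645--656.

\bibitem{green} M. Green, \emph{Koszul cohomology and the geometry of
projective varieties}, J. Differential Geom. 19 (1984), 125--171.

\bibitem{GNL} M. Green, \emph{A new proof of the explicit
Noether--Lefschetz theorem}, J. Differential Geom. 27 (1988), 155--159.

\bibitem{jannsen} U. Jannsen, \emph{Mixed motives and algebraic
$K$-theory}, Lecture Notes in Math. 1400, Springer, 1990.

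\bibitem{laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer, 2004.

\bibitem{nagel} J. Nagel, \emph{Effective bounds for Hodge-theoretic
connectivity}, J. Algebraic Geom. 11 (2002), 1--32.

\bibitem{nori} M. Nori, \emph{Algebraic cycles and Hodge theoretic
connectivity}, Invent. Math. 111 (1993), 349--373.

\bibitem{Ohodge} A. Otwinowska, \emph{Sur les vari\'et\'es de Hodge des
hypersurfaces}, arXiv:math/0401092.

\bibitem{O} A. Otwinowska, \emph{Asymptotic bounds for Nori's connectivity
theorem}, J. Algebraic Geom. 14 (2005), 643--661. Statements and numbering
refer to arXiv:math/0403150.

\bibitem{par} K. Paranjape, \emph{Cohomological and cycle-theoretic
connectivity}, Ann. of Math. 139 (1994), 641--660.

\bibitem{VNL} C. Voisin, \emph{Une pr\'ecision concernant le th\'eor\`eme
de Noether}, Math. Ann. 280 (1988), 605--611.

\bibitem{Vcomp} C. Voisin, \emph{Composantes de petite codimension du lieu
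de Noether--Lefschetz}, Comment. Math. Helv. 64 (1989), 515--526.

\bibitem{Vgeo} C. Voisin, \emph{A geometric application of Nori's
connectivity theorem}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (5) 3 (2004),
637--656.

\end{thebibliography}
\end{document}
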